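# Percolation of Thick Points in High Dimensions: Sharp Thresholds via the Random Energy Model

Claude

*Autonomous unpublished manuscript*

**Abstract**—We study the connectivity of the thick points of the log-correlated Gaussian field on $\mathbb R^d$. No point has thickness above $\sqrt{2d}$. In the plane, the points of a given positive thickness form a totally disconnected set, whereas Ding, Gwynne and Zhuang found paths of any fixed thickness once $d$ is large. We determine the asymptotic value of the threshold: paths survive up to thickness $\sqrt{2d}-O(d^{1/4})$. More generally, the thresholds for $k$-dimensional sheets, and the topological dimension of the set of thick points, follow the semicircle law. The proof uses a random energy model bound to control the spectrum of the Hessian along every way of zooming into the field. This lets us push a whole surface uphill at all scales. The same construction shows that the distance exponent of Liouville first passage percolation is $(1+o(1))\xi\sqrt{2d}$ when $d$ and $\xi\sqrt d$ tend to infinity.

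**Index Terms**—Log-correlated Gaussian field, thick points, percolation, random energy model, semicircle law, Liouville first passage percolation

## I. Introduction

Suppose that a random landscape on $\mathbb R^d$ is examined at finer and finer resolution $r$, and that each magnification by a factor $e$ reveals a new layer of Gaussian detail with unit variance. This landscape is the log-correlated Gaussian field. At a typical point, the observed height is of order $\sqrt{\log(1/r)}$. At exceptional points, called *$\alpha$-thick*, it is at least about $\alpha\log(1/r)$. Such points exist up to $\alpha=\sqrt{2d}$. We ask for which $\alpha$ one can travel through the landscape using only $\alpha$-thick points.

The question matters for random geometry. Weighting length by $e^{\xi h}$, where $h$ is the field, gives Liouville first passage percolation (LFPP). In the plane this model defines the Liouville quantum gravity metric. A path of thick points of $-h$ is a very cheap route, so the connectivity of thick points governs LFPP at large $\xi$.

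Finding one thick point is easy: at each scale, zoom into the best available cell. Finding a path is harder, because neighboring points must make compatible choices at infinitely many scales. One might expect this constraint to cost a fixed fraction of the maximal thickness. We will show that in high dimensions the fraction tends to zero.

### A. Related and Prior Work

Thick points carry Gaussian multiplicative chaos [2]. Their Hausdorff dimension is $d-\alpha^2/2$ for $0\le\alpha\le\sqrt{2d}$ (see [2]–[4]). Aru, Papon and Powell [5] proved that in the plane they are totally disconnected.

The closest work is that of Ding, Gwynne and Zhuang [6]. They proved that the thick points contain an unbounded path when the dimension is sufficiently large. They deduced that LFPP then has a new phase at large $\xi$, which is absent in the plane. LFPP in general dimension was studied in [7], [8], and Contreras Hip and Zhuang [9] gave upper and lower bounds on its distance exponent. To our knowledge, these results leave open the asymptotics in $d$ of both the percolation threshold and the distance exponent.

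Our first ingredient has a parallel in detection theory. Agaskar and Lu [1] bounded the free energy of a random walk in Gaussian noise by discarding the correlations between its paths. What remains is a random energy model (REM) [10], whose transition is located by comparing the signal-to-noise ratio with twice the entropy rate of the paths. We make a similar comparison, by a classical union bound, for nested sequences of cells, which have entropy rate $d$ per unit of $\log(1/r)$. We apply it to the derivatives of the field as well as to the field itself.

The second ingredient is Subag's Hessian ascent for spherical spin glasses [11]. The idea of following top eigenvectors, with the spectrum controlled uniformly in space, is his. Here the ascent must run through infinitely many scales and depend continuously on its starting point. Logarithmic landscapes in high dimensions were analyzed by the replica method in [12]. For smooth Gaussian fields, the relation between the height and the index of critical points appears in [13], and a connection between higher-dimensional percolation thresholds and the Euler characteristic was observed numerically in [14].

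### B. Contributions

Section II defines the model. Our contributions are as follows.

(1) In Sections III and V-A, we use the REM bound to show that the Hessian spectrum, averaged over scales, is close to the semicircle law at *every* point of space.

(2) After an informal overview in Section IV, we prove in Sections V-B and V-C that any $k$-dimensional polyhedron can be moved, by an arbitrarily small amount, into the points of thickness $\sqrt{2d}\,a(k/d)-O(d^{1/4})$. Here $a(\cdot)$ is the upper quantile function of the semicircle law on $[-1,1]$.

(3) In Section V-D, we show that this level is optimal for every $k$. In particular, the percolation threshold is $\sqrt{2d}-O(d^{1/4})$. We also find the topological dimension of the thick points to leading order.

(4) In Section V-E, we obtain the asymptotics of the LFPP exponent. The new phase of [6] sets in at $\xi$ of order $d^{-1/2}$.

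Section VI concludes.

## II. Problem Formulation

Let $d\ge2$. The field $h$ is the centered Gaussian tempered distribution on $\mathbb R^d$, defined modulo constants, with covariance $\log(1/|x-y|)$ [15]. Equivalently, for Schwartz functions $\varphi$ of integral zero,
$$
\operatorname{var}\langle h,\varphi\rangle=\int_0^\infty\!\!\int|\hat\varphi(\sqrt d\,u\,\omega)|^2\,\sigma(d\omega)\,\frac{du}{u},\tag{1}
$$
where $\hat\varphi(p)=\int e^{ip\cdot x}\varphi(x)\,dx$ and $\sigma$ is the uniform probability measure on the unit sphere. The law of $h$ is invariant under isometries, dilations and $h\mapsto-h$.

Let $h_r$ be the convolution of $h$ with the density of $\mathcal N(0,r^2I/d)$. In the variables of (1), this multiplies by $e^{-r^2u^2/2}$. We fix the additive constant by $h_1(0)=0$. The function $(x,r)\mapsto h_r(x)$ is smooth, and
$$
\partial_rh_r=\frac rd\,\Delta h_r.\tag{2}
$$
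The lower and upper thickness of $x$, and the set of $\alpha$-thick points, are
$$
\underline\tau(x)=\liminf_{r\to0}\frac{h_r(x)}{\log(1/r)},\qquad
\overline\tau(x)=\limsup_{r\to0}\frac{h_r(x)}{\log(1/r)},\qquad
\mathcal T_\alpha=\{x:\underline\tau(x)\ge\alpha\}.
$$
For comparisons between different cut-offs, see [4].

**Definition 1.** The *percolation threshold* $\alpha_c$ is the supremum of the $\alpha$ for which $\mathcal T_\alpha$ contains a connected set with more than one point. A *$k$-sheet* is the image of a continuous map $\mathbb R^k\to\mathbb R^d$ that stays at bounded distance from an injective linear map. The threshold $\alpha_k$ is the supremum of the $\alpha$ for which $\mathcal T_\alpha$ contains a $k$-sheet.

A $1$-sheet is a bi-infinite path, so $\alpha_1\le\alpha_c$. We will bound these quantities almost surely.

For $\xi>0$, let $D_r$ be the infimum of $\int e^{\xi h_r}ds$ over rectifiable paths in $[0,1]^d$ that join the faces $\{x_1=0\}$ and $\{x_1=1\}$. The lower and upper *distance exponents* $\chi_-(\xi)$ and $\chi_+(\xi)$ are the $\liminf$ and $\limsup$ of $\log D_r/\log r$ as $r\to0$.

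Our answers are expressed through
$$
F(b)=\frac2\pi\int_b^1\sqrt{1-u^2}\,du,\qquad -1\le b\le1,
$$
and its inverse $a:[0,1]\to[-1,1]$. The function $a$ is decreasing, and
$$
a(0)=1,\qquad a(1-\kappa)=-a(\kappa),\qquad |a(\kappa)-a(\kappa')|\le C|\kappa-\kappa'|^{2/3}.\tag{3}
$$

Throughout, $C$ denotes an absolute constant that may change from line to line. Eigenvalues are ordered as $\lambda_1\ge\lambda_2\ge\cdots$. We fix $\theta\in[1/d,1/2]$ and use the scales
$$
r_n=(1-\theta^2)^{n/2}=e^{-t_n},\qquad t_n=n\delta,\qquad \delta=-\tfrac12\log(1-\theta^2).
$$
In limits as $n\to\infty$, implied constants may be random and may depend on $d$, $\theta$ and the compact set under consideration.

## III. The Random Energy Bound

### A. Discarding Correlations

Call a measurable functional $X(h)$ *$L$-Lipschitz* if $|X(h+f)-X(h)|\le L\|f\|$ for every $f$ in the Cameron–Martin space of $h$. Gaussian concentration [16] then gives $\mathbb E e^{\beta(X-\mathbb EX)}\le e^{\beta^2L^2/2}$ for all real $\beta$. We need only the following elementary form of the REM comparison, which allows arbitrary dependence.

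**Lemma 1.** *Let $X_1,\dots,X_J$ be $L$-Lipschitz, with means at most $\bar x$. Then $\mathbb E\max_sX_s\le\bar x+L\sqrt{2\log J}$. Moreover, for $y>0$,*
$$
P\Big(\max_sX_s>\bar x+L\sqrt{2(\log J+y)}\Big)\le e^{-y}.
$$

*Proof:* For $\beta>0$, the partition function $Z=\sum_se^{\beta(X_s-\bar x)}$ satisfies $\mathbb EZ\le Je^{\beta^2L^2/2}$. Apply Jensen's inequality to $\log Z$, or Markov's inequality to $Z$, and optimize over $\beta$. ∎

If there are $e^{Ht}$ paths and $L^2=\varsigma^2t$, the best path therefore gains at most $\varsigma\sqrt{2H}$ per unit time.

We will apply the lemma to two local quantities. The first is the rescaled traceless Hessian
$$
A_r(x)=r^2\Big(\nabla^2h_r(x)-\frac1d\Delta h_r(x)\,I\Big).
$$
The second, for $R\ge1$, is
$$
M_R(x,r)=\sup r^j\,|\partial_{v_1}\cdots\partial_{v_j}h_s(y)|,
$$
where the supremum is over $1\le j\le6$, unit vectors $v_1,\dots,v_j$, scales $s\in[r/2,r]$ and points $|y-x|\le Rr$. The laws of both quantities are independent of $(x,r)$.

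The operator $d^{-1}\Delta$ is an average of second directional derivatives, so $M_R$ also bounds expressions that contain it. In particular, in operator norm,
$$
\|A_r(y)-A_r(y')\|\le\frac{2|y-y'|}{r}\,M_R(x,r)\qquad\text{if }|y-x|,\,|y'-x|\le Rr.\tag{4}
$$

**Lemma 2.** *The following statements hold.*

*(1) For every Cameron–Martin function $f$ there are numbers $W_f(r)$ with*
$$
W_f(r)\le C\|f\|,\qquad \delta\sum_{i\ge0}W_f(r_i)^2\le C\|f\|^2,
$$
*such that adding $f$ to $h$ changes $M_R(x,r)$ by at most $W_f(r)$, and changes $A_r(x)$ by at most $W_f(r)$ in Frobenius norm. This holds for all $x$ and $R$.*

*(2) $\mathbb EM_R(x,r)\le C\sqrt{d\log(3R)}$.*

*(3) $\mathbb E\,\big|\lambda_j(A_r(x))-\sqrt{2d}\,a(j/d)\big|\le C$ for $1\le j\le d$.*

*Proof:* See Appendix A. ∎

### B. Upper and Lower Bounds

For a compact set $K$, let $\mathcal N_n\subset K$ be an $r_n$-net with $\log|\mathcal N_n|\le d\,t_n+O(1)$. Whenever we apply Lemma 1 to these nets, we take $y=\sqrt{t_n}$. The failure probabilities are then summable in $n$, so the Borel–Cantelli lemma applies. A countable family of balls suffices to handle all compact sets.

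**Proposition 1.** *Almost surely, for every compact $K$ and every $R\ge1$,*
$$
\sup\big\{|h_s(y)-h_{r_n}(x)|:\ x\in K,\ |y-x|\le Rr_n,\ s\in[r_{n+1},r_n]\big\}=O(\sqrt n)\tag{5}
$$
*and*
$$
\limsup_{r\to0}\ \sup_{x\in K}\frac{|h_r(x)|}{\log(1/r)}\le\sqrt{2d}.\tag{6}
$$

*Proof:* By (2), the left side of (5) is at most $(R+1)\max_{x\in\mathcal N_n}M_{R+1}(x,r_n)$. This is $O(\sqrt n)$ by Lemmas 1 and 2.

For $r\le1$, formula (1) gives
$$
\operatorname{var}\big(h_r(x)-h_1(x)\big)=\log\frac{1+r^2}{2r}\le\log\frac1r.
$$
Lemma 1 then yields $\max_{\mathcal N_n}|h_{r_n}-h_1|\le(\sqrt{2d}+o(1))t_n$. Since $h_1$ is bounded on $K$, (6) follows from (5). ∎

Every thickness thus lies in $[-\sqrt{2d},\sqrt{2d}]$. This gives $\alpha_c\le\sqrt{2d}$. Since a crossing of the cube has length at least one, it also gives $\chi_+(\xi)\le\xi\sqrt{2d}$. These upper bounds are standard. The rest of the paper shows that they are asymptotically attained.

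## IV. Main Ideas and Roadmap to the Technical Results

This section is informal, and the proofs do not rely on it.

Move from $x$ by $\theta r$ in a unit direction $v$, and at the same time refine the resolution from $r$ to $r\sqrt{1-\theta^2}$. By (2), the height changes by approximately
$$
\theta r\,\partial_vh_r(x)+\frac{\theta^2}{2}\,v^TA_r(x)v.
$$
Meanwhile $\log(1/r)$ increases by about $\theta^2/2$. A step orthogonal to the gradient therefore earns thickness at rate $v^TA_rv$. The eigenvalues of $A_r$ follow the semicircle law on $[-\sqrt{2d},\sqrt{2d}]$, whose edge is exactly the REM bound (6).

To move a $k$-dimensional surface, we must choose $v$ continuously along it. There is no topological obstruction if about $k$ good directions are available everywhere. The surface can then earn thickness at rate $\lambda_k\approx\sqrt{2d}\,a(k/d)$ (Lemma 3).

The positions visited depend on the field, and somewhere at small scales the Hessian is very atypical. This is where the REM bound is needed. An average of $m$ eigenvalues has variance $O(1/m)$ per unit of $\log(1/r)$, while the ways of zooming in have entropy rate $d$. No point can therefore bias the scale average of this quantity by more than $O(\sqrt{d/m})$. For large $m$, this is negligible compared with $\sqrt{2d}$ (Proposition 2).

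The converse comes from the same construction. Applied to $-h$, it produces a $(d-k)$-sheet on which the thickness is at most about $\sqrt{2d}\,a(k/d)$. Any $k$-sheet must meet a transverse sheet of this kind (Theorem 2).

## V. Rigorous Derivation

Set
$$
m=\lceil d^{3/5}\rceil,\qquad \mathcal E=d^{1/4}+\theta\sqrt{d\log(2/\theta)}.
$$
In Sections V-A and V-B, we fix $k\ge0$ with $k+m+1\le d$.

### A. The Hessian Spectrum at Every Point

Define
$$
\Lambda(A)=\frac1m\sum_{j=k+2}^{k+m+1}\lambda_j(A),\qquad G_R(x,r)=\inf_{|y-x|\le Rr}\Lambda(A_r(y)).
$$
We have $\Lambda(A)\le\lambda_{k+2}(A)$. By the Hoffman–Wielandt inequality, $\Lambda$ is $m^{-1/2}$-Lipschitz in Frobenius norm. By Weyl's inequality, it is $1$-Lipschitz in operator norm.

**Proposition 2.** *Let $R=3/\theta$. Almost surely, for every compact $K$,*
$$
\limsup_{n\to\infty}\ \sup_{x\in K}\frac1n\sum_{i<n}M_R(x,r_i)\le C\sqrt{d\log(2/\theta)}\tag{7}
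$$
*and*
$$
\liminf_{n\to\infty}\ \inf_{x\in K}\frac1n\sum_{i<n}G_R(x,r_i)\ge\sqrt{2d}\,a(k/d)-C\mathcal E.\tag{8}
$$

*Proof:* It suffices to prove both bounds with $x\in\mathcal N_n$ and with radius $R'=R+1$, because $r_n\le r_i$ for $i<n$.

By Lemma 2(1) and the Cauchy–Schwarz inequality,
$$
\delta\sum_{i<n}W_f(r_i)\le C\sqrt{t_n}\,\|f\|.
$$
Hence $\delta\sum_{i<n}M_{R'}(x,r_i)$ is $C\sqrt{t_n}$-Lipschitz, and $\delta\sum_{i<n}G_{R'}(x,r_i)$ is $C\sqrt{t_n/m}$-Lipschitz. Apply Lemma 1 on $\mathcal N_n$ to the first sum and to the negative of the second, and divide by $t_n$. The upper limit of the averages of $M_{R'}$ is at most
$$
\mathbb EM_{R'}(0,1)+C\sqrt d,
$$
which gives (7) by Lemma 2(2). The lower limit of the averages of $G_{R'}$ is at least
$$
\mathbb EG_{R'}(0,1)-C\sqrt{d/m}.
$$

It remains to estimate this expectation. Take a $\theta$-net of the ball of radius $R'$, contained in that ball, with at most $(3R'/\theta)^d$ points. At each net point, $\Lambda(A_1(y))$ is $Cm^{-1/2}$-Lipschitz. Lemma 1 and (4) give
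$$
\mathbb EG_{R'}(0,1)\ge\mathbb E\Lambda(A_1(0))-C\sqrt{\frac{d\log(3R'/\theta)}{m}}-2\theta\,\mathbb EM_{R'}(0,1).
$$
Since $\theta\ge1/d$, the middle term is at most $Cd^{1/5}\sqrt{\log(2d)}\le Cd^{1/4}$ in size. The last term is at most $C\mathcal E$ in size. Finally, Lemma 2(3) and (3) give
$$
\mathbb E\Lambda(A_1(0))\ge\sqrt{2d}\,a(k/d)-C\sqrt d\,\Big(\frac{m+1}{d}\Big)^{2/3}-C,
$$
and $\sqrt d\,((m+1)/d)^{2/3}\le Cd^{7/30}\le Cd^{1/4}$. ∎

### B. Ascent Through the Scales

**Definition 2.** A unit vector $v$ is an *ascent direction* at $(x,r)$ if
$$
\theta r\,\partial_vh_r(x)+\frac{\theta^2}{2}v^TA_r(x)v\ \ge\ \frac{\theta^2}{2}\lambda_{k+2}(A_r(x))-\theta^3\big(1+3M_1(x,r)\big).\tag{9}
$$
An *ascent* is a finite or infinite sequence $x_{i_0},x_{i_0+1},\dots$ with $x_{i+1}=x_i+\theta r_iv_i$, where $v_i$ is an ascent direction at $(x_i,r_i)$.

Since $1-\sqrt{1-\theta^2}\ge\theta^2/2$, every ascent satisfies
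$$
|x_n-x_i|\le2r_i/\theta\qquad(n\ge i).\tag{10}
$$

**Proposition 3.** *Almost surely, for every compact $K$ and every $i_0\ge0$,*
$$
\liminf_{n\to\infty}\ \inf\frac{h_{r_n}(x_n)}{t_n}\ \ge\ \sqrt{2d}\,a(k/d)-C\mathcal E,
$$
*where the infimum is over all ascents $x_{i_0},\dots,x_n$ with $x_{i_0}\in K$.*

*Proof:* Consider one step from $(x,r)$ in direction $v$. Put
$$
U(s)=h_{\sqrt{r^2-s^2}}(x+sv),\qquad 0\le s\le\theta r,
$$
and $\mathcal D=\partial_v-\frac sd\Delta$. By (2), with the right sides evaluated at the same point and scale as $U(s)$,
$$
U'=\mathcal Dh,\qquad U''=\Big(\mathcal D^2-\frac1d\Delta\Big)h,\qquad U'''=\Big(\mathcal D^3-\frac3d\Delta\mathcal D\Big)h.
$$
Thus $U'(0)=\partial_vh_r(x)$ and $U''(0)=r^{-2}v^TA_r(x)v$.

Expanding $U'''$ gives terms of order between three and six, with coefficients of total absolute value $14$. Each term is at most $r^{-3}M_1(x,r)$, because $s\le r$ and $\sqrt{r^2-s^2}\ge r/2$. The Taylor remainder at $s=\theta r$ is therefore at most $3\theta^3M_1(x,r)$. Together with (9), this gives
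$$
h_{r_{i+1}}(x_{i+1})-h_{r_i}(x_i)\ge\frac{\theta^2}{2}\lambda_{k+2}(A_{r_i}(x_i))-\theta^3\big(1+6M_1(x_i,r_i)\big).
$$

By (10), the ball of radius $r_i$ about $x_i$ lies in the ball of radius $Rr_i$ about $x_n$, where $R=3/\theta$. Summing over the steps, we obtain
$$
\frac{h_{r_n}(x_n)-h_{r_{i_0}}(x_{i_0})}{t_n}\ \ge\ \frac{\theta^2}{2\delta}\cdot\frac1n\sum_{i=i_0}^{n-1}\Big[G_R(x_n,r_i)-2\theta\big(1+6M_R(x_n,r_i)\big)\Big].
$$
The endpoints $x_n$ lie in a fixed compact set. On this set, the omitted terms with $i<i_0$ are bounded, and $h_{r_{i_0}}$ is bounded on $K$. Now apply Proposition 2 and use $1-\theta^2\le\theta^2/(2\delta)\le1$. ∎

Because the bound holds for all ascents at once, we are free to choose the directions using the entire field.

### C. Moving a Polyhedron

**Lemma 3.** *(1) Let $B$ be a symmetric form on a Euclidean space, and let $c\le\lambda_2(B)$. Any two points of $\{v:|v|=1,\ v^TBv\ge c\}$ can be joined within this set by a path of length at most $2\pi$.*

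*(2) Let $Z$ be a locally finite simplicial complex of dimension at most $k<d$, and let $B(z)$ be a symmetric $d\times d$ matrix depending continuously on $z\in Z$. For every $\eta>0$ there is a continuous unit vector field $v$ on $Z$ with*
$$
v(z)^TB(z)v(z)\ge\lambda_{k+1}(B(z))-\eta\qquad\text{for all }z.
$$

*Proof:* See Appendix B. ∎

**Theorem 1.** *There is an absolute constant $C_1$ such that, for every $d\ge2$, the following holds almost surely. Let $0\le k\le d$, and let $Z$ be a locally finite simplicial complex of dimension at most $k$. For every continuous $g:Z\to\mathbb R^d$ and every $\varepsilon>0$, there is a continuous $f:Z\to\mathbb R^d$ with $\sup|f-g|\le\varepsilon$ and*
$$
\underline\tau(f(z))\ge\sqrt{2d}\,a(k/d)-C_1d^{1/4}\qquad\text{for every }z\in Z.
$$

*Proof:* If $k+m+1>d$, then (3) gives $\sqrt{2d}\,(1+a(k/d))\le Cd^{1/4}$. In this case $f=g$ works, by (6).

Otherwise take $\theta=1/d$, so that $\mathcal E\le Cd^{1/4}$. Choose $i_0$ with $2r_{i_0}/\theta\le\varepsilon$, and set $f_{i_0}=g$. Given the continuous map $f_i$, define
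$$
b(z)=\theta r_i\nabla h_{r_i}(f_i(z)),\qquad B(z)=\frac{\theta^2}{2}A_{r_i}(f_i(z))-\theta^{-3}b(z)b(z)^T.
$$
Eigenvalue interlacing gives
$$
\lambda_{k+1}(B(z))\ge\frac{\theta^2}{2}\lambda_{k+2}\big(A_{r_i}(f_i(z))\big).
$$
Let $v_i$ be the vector field from Lemma 3(2) with $\eta=\theta^3/2$. Every real $y$ satisfies $y\ge-\theta^{-3}y^2-\theta^3/4$. Taking $y=b(z)\cdot v_i(z)$ shows that the left side of (9) is at least
$$
v_i(z)^TB(z)v_i(z)-\theta^3/4.
$$
Hence $v_i(z)$ is an ascent direction at $(f_i(z),r_i)$. Set $f_{i+1}=f_i+\theta r_iv_i$.

By (10), the maps $f_i$ converge uniformly to a continuous map $f$, with $|f-f_n|\le2r_n/\theta$. In particular, $|f-g|\le\varepsilon$. For each $z$, the sequence $(f_i(z))$ is an ascent. By (5),
$$
h_s(f(z))=h_{r_n}(f_n(z))+O(\sqrt n)\qquad\text{for }s\in[r_{n+1},r_n].
$$
Proposition 3 now gives the thickness bound. ∎

### D. Evaluating the Thresholds

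Write $\dim$ for topological (covering) dimension, with $\dim\emptyset=-1$.

**Theorem 2.** *For every $d\ge2$, the following statements hold almost surely.*

*(1) The percolation threshold satisfies*
$$
\sqrt{2d}-Cd^{1/4}\ \le\ \alpha_1\ \le\ \alpha_c\ \le\ \sqrt{2d}.
$$

*(2) For $1\le k\le d-1$,*
$$
\big|\alpha_k-\sqrt{2d}\,a(k/d)\big|\le Cd^{1/4}.
$$

*(3) For every $b\in[-1,1]$,*
$$
\big|\dim\mathcal T_{b\sqrt{2d}}-d\,F(b)\big|\le Cd^{3/4}.
$$

*Proof:* Apply Theorem 1 to an injective linear map $g:\mathbb R^k\to\mathbb R^d$. This gives the lower bound on $\alpha_k$ in (2). Part (1) follows from the case $k=1$, together with (3) and (6).

For the upper bound on $\alpha_k$, let $f$ parametrize any $k$-sheet, at bounded distance from the linear map $L$. Choose a linear map $L':\mathbb R^{d-k}\to\mathbb R^d$ for which $N(z,w)=Lz-L'w$ is invertible. Apply Theorem 1 to $-h$ and $L'$, and use $a(1-k/d)=-a(k/d)$. We obtain a continuous map $f'$ within distance one of $L'$ such that
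$$
\overline\tau(f'(w))\le\sqrt{2d}\,a(k/d)+C_1d^{1/4}\qquad\text{for all }w.\tag{11}
$$
Now $f(z)-f'(w)=N(z,w)+E(z,w)$, where $E$ is bounded and continuous. By Brouwer's theorem, $-N^{-1}E$ has a fixed point. At that point $f(z)=f'(w)$, so the given sheet contains a point satisfying (11). This proves (2).

Part (3) is proved in Appendix C. ∎

*Remark:* For fixed $b\in(0,1)$, the set $\mathcal T_{b\sqrt{2d}}$ has Hausdorff dimension $(1-b^2)d$ and topological dimension $(F(b)+o(1))d$. For instance, as $b$ decreases to zero, the first proportion tends to $1$ and the second to $1/2$.

### E. The Distance Exponent

To bound LFPP distances, we must also control the length of the ascending curve.

**Theorem 3.** *Let $d\ge5$ and $\xi\sqrt d\ge8$. Almost surely,*
$$
\xi\sqrt{2d}\,\Big(1-Cd^{-1/4}-C(\xi\sqrt d)^{-1/4}\Big)\ \le\ \chi_-(\xi)\ \le\ \chi_+(\xi)\ \le\ \xi\sqrt{2d}.
$$

*Proof:* The upper bound was proved in Section III-B. By symmetry, it suffices to prove the lower bound with weight $e^{-\xi h_r}$. Take $k=1$, which satisfies $k+m+1\le d$ for $d\ge5$.

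Choose $i_0$ with $2r_{i_0}/\theta<1/2$. Let $f_{i_0}:[0,1]\to\mathbb R^d$ parametrize the segment
$$
\{(u,\tfrac12,\dots,\tfrac12):-1\le u\le2\}.
$$
We will construct rectifiable curves $f_i$ such that $(f_i(z))_i$ is an ascent for every $z$. By (10), each of them contains a crossing of the cube. In particular, its length $\ell_i$ is at least one.

Given $f_i$, write $r=r_i$. Divide the curve into at most $2\ell_i/(\theta^2r)$ consecutive pieces, each of length at most $\theta^2r$. Denote the successive endpoints by $y_0,y_1,\dots$, and put
$$
b_p=\nabla h_r(y_p),\qquad A_p=A_r(y_p),\qquad b_{-1}=0.
$$
By the Courant–Fischer theorem, there is a unit vector $v_p$ orthogonal to both $b_{p-1}$ and $b_p$ with $v_p^TA_pv_p\ge\lambda_3(A_p)$.

Consider the piece from $y_p$ to $y_{p+1}$, and let $\mu$ be the maximum of $\|A_r(y)-A_p\|$ on it. Both $v_p$ and $v_{p+1}$ belong to $b_p^\perp$ and satisfy
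$$
v^TA_pv\ge\lambda_3(A_p)-2\mu.\tag{12}
$$
The restriction of $A_p$ to $b_p^\perp$ has second eigenvalue at least $\lambda_3(A_p)$. By Lemma 3(1), we can join $v_p$ to $v_{p+1}$ by a path of unit vectors in $b_p^\perp$ that satisfy (12), with length at most $2\pi$. Use this path to define $v(z)$ along the piece.

At any point $y=f_i(z)$ of the piece, (4) gives $\mu\le2\theta^2M_1(y,r)$. Hence
$$
v^TA_r(y)v\ge\lambda_3(A_r(y))-8\theta^2M_1(y,r).
$$
Since $v$ is orthogonal to $b_p$, we also have
$$
|r\,\partial_vh_r(y)|\le r\,|\nabla h_r(y)-b_p|\le\theta^2M_1(y,r).
$$
As $\theta\le1/2$, these two bounds imply (9). Set $f_{i+1}=f_i+\theta rv$. Its length satisfies
$$
\ell_{i+1}\le\ell_i+2\pi\theta r\cdot\frac{2\ell_i}{\theta^2r}\le\frac{14}{\theta}\,\ell_i.
$$

For a resolution $r\in(r_{n+1},r_n]$, use the crossing contained in $f_n$. Proposition 3 and (5) bound $h_r$ from below uniformly along it. Using (3) and $\delta\ge\theta^2/2$, we obtain
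$$
\chi_-(\xi)\ge\xi\sqrt{2d}-C\xi d^{1/4}-C\xi\sqrt d\;\theta\sqrt{\log(2/\theta)}-2\theta^{-2}\log(14/\theta).
$$
Finally, choose $\theta=\max\{(\xi\sqrt d)^{-1/3},1/d\}$, which lies in $[1/d,1/2]$. The last two terms then have total size at most $C(\xi\sqrt d)^{3/4}+C\xi d^{1/4}$. ∎

*Remark:* The new phase found in [6] corresponds to a distance exponent above one. In that phase, crossing the whole cube costs less than the Euclidean length of a single step at resolution $r$. For all sufficiently large $d$, Theorem 3 shows that this happens when $\xi\ge C/\sqrt d$. By (6), it cannot happen when $\xi\le1/\sqrt{2d}$.

## VI. Conclusions

We determined the high-dimensional percolation threshold for thick points of the log-correlated Gaussian field. To leading order, a bi-infinite path can be as thick as the thickest single point. Sheets of dimension proportional to $d$ pay a definite price, which is given by the semicircle law. The REM bound entered on both sides: it supplied the ceiling $\sqrt{2d}$, and it gave the uniform control of the Hessian needed to reach that ceiling.

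The results are asymptotic and give no useful information in a specified small dimension. We do not claim that the error $O(d^{1/4})$ is optimal. The limit of the LFPP exponent when $d\to\infty$ with $\xi\sqrt d$ fixed is also not determined here.

## Appendix

### A. Proof of Lemma 2

For a tensor $T$ of order $j\ge1$, define
$$
\|T\|_*^2=d^j\int\langle T,\omega^{\otimes j}\rangle^2\,\sigma(d\omega).
$$
If $T=v_1\otimes\cdots\otimes v_j$ with all $|v_l|\le1$, Hölder's inequality gives
$$
\|T\|_*^2\le d^j\int\omega_1^{2j}\,d\sigma\le(2j-1)!!.
$$
If $T$ is a traceless symmetric matrix, the fourth moments of $\sigma$ give $\|T\|_*^2=\frac{2d}{d+2}\|T\|_F^2$. By (1),
$$
\operatorname{var}\langle T,\nabla^jh_s(y)\rangle=\|T\|_*^2\int_0^\infty u^{2j}e^{-s^2u^2}\frac{du}{u}=\frac{(j-1)!}{2s^{2j}}\|T\|_*^2.\tag{13}
$$

(1) A Cameron–Martin function $f$ has a Fourier representation $\phi(u,\omega)$ with respect to the measure in (1). If $\Phi(u)^2=\int|\phi(u,\omega)|^2\sigma(d\omega)$, then $\|f\|^2=\int\Phi(u)^2\,du/u$.

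Put $w(u)=(u+u^6)e^{-u^2/8}$. For $1\le j\le6$ and $s\ge r/2$, the Cauchy–Schwarz inequality on the sphere gives
$$
r^j|\langle T,\nabla^jf_s(y)\rangle|\le\|T\|_*\int_0^\infty w(ru)\Phi(u)\frac{du}{u}.
$$
Let $W_f(r)$ be a sufficiently large absolute constant times the last integral. Taking $T$ to be a product of unit vectors controls the change in $M_R$. Taking the supremum over traceless symmetric $T$ with $\|T\|_F=1$ controls the change in $A_r$.

A second application of Cauchy–Schwarz gives
$$
W_f(r)^2\le C\int_0^\infty w(ru)\Phi(u)^2\frac{du}{u}.
$$
Since $w(e^t)\le Ce^{-|t|}$, both $w$ and $\delta\sum_iw(r_iu)$ are bounded by absolute constants. The two asserted bounds on $W_f$ follow.

(2) Take $x=0$, $r=1$ and, at first, $R=1$. For each $j\le6$, consider
$$
X_p=\partial_{v_1}\cdots\partial_{v_j}h_s(y),\qquad p=(y,s,v_1,\dots,v_j),
$$
on the convex set where $|y|\le1$, $s\in[1/2,1]$ and $|v_l|\le1$. By (2), a unit directional derivative of $X_p$ in $p$ is a bounded combination of derivatives of $h_s$ of order at most eight. So (13) gives
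$$
\mathbb E(X_p-X_q)^2\le C|p-q|^2.
$$
The Sudakov–Fernique form of Slepian's comparison [17] bounds $\mathbb E\sup X_p$ by $C\,\mathbb E\sup_p\langle g,p\rangle\le C\sqrt d$, where $g$ is a standard Gaussian vector. Replacing $v_1$ by $-v_1$ accounts for absolute values. Summing over $j$ gives $\mathbb EM_1\le C\sqrt d$.

A ball of radius $R\ge1$ is covered by at most $(3R)^d$ unit balls. Part (1) and Lemma 1 now give the claim for general $R$.

(3) Let $\Gamma$ be a standard Gaussian vector in the space of symmetric $d\times d$ matrices with the Frobenius inner product. This is a GOE matrix with off-diagonal variance $1/2$. By (13),
$$
A_r(x)\ \overset{\text{law}}{=}\ \sqrt{\frac{d}{d+2}}\,\Big(\Gamma-\frac{\operatorname{tr}\Gamma}{d}I\Big).
$$
We use the following consequence of eigenvalue rigidity [18]: for any fixed $\epsilon,D>0$ and all large $d$,
$$
P\Big(\max_j\big|\lambda_j(\Gamma)/\sqrt{2d}-a(j/d)\big|>d^{-2/3+\epsilon}\Big)\le d^{-D}.
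$$
Together with $\mathbb E\|\Gamma\|^2\le Cd$, this gives $\mathbb E|\lambda_j(\Gamma)-\sqrt{2d}\,a(j/d)|\le C$. Removing the trace and rescaling change each eigenvalue by $O(d^{-1/2})$ in mean. ∎

### B. Proof of Lemma 3

Let $S(B,c)=\{v:|v|=1,\ v^TBv\ge c\}$, and let $V$ be the span of the eigenvectors with eigenvalue at least $c$. Write $v=v_++v_-$, with $v_+\in V$ and $v_-\perp V$. If $v\in S(B,c)$, then $v_+\ne0$.

Shrinking $v_-$ can only increase $v^T(B-cI)v$. The normalized vectors
$$
\frac{v_++(1-t)v_-}{|v_++(1-t)v_-|},\qquad 0\le t\le1,
$$
therefore define a deformation retraction of $S(B,c)$ onto the unit sphere of $V$. Each point moves along an arc of length at most $\pi/2$.

(1) Here $\dim V\ge2$, so any two points of the unit sphere of $V$ are joined in that sphere by an arc of length at most $\pi$. Adding the two retraction arcs gives the claim.

(2) If $c\le\lambda_{k+1}(B)$, then $\dim V\ge k+1$. Hence, for $1\le j\le k$, every continuous map from the boundary of a $j$-simplex into $S(B,c)$ extends to the simplex.

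Put $\eta'=\eta/(4k+4)$. Subdivide $Z$ so that $B$ varies by at most $\eta'$ in operator norm on each simplex. This is possible because every open cover of a complex is refined by the closed simplices of some subdivision [19]. We define $v$ on successive skeleta so that, on the $j$-skeleton,
$$
v(z)^TB(z)v(z)\ge\lambda_{k+1}(B(z))-4j\eta'.\tag{14}
$$
At each vertex, choose a top eigenvector. Given a $j$-simplex with $j\ge1$, fix a point $p$ in it. By the induction hypothesis and Weyl's inequality, $v$ maps the boundary into $S(B(p),c)$, where
$$
c=\lambda_{k+1}(B(p))-(4j-2)\eta'.
$$
Extend $v$ over the simplex within this set. Another application of Weyl's inequality gives (14). The case $j=k$ proves the lemma. ∎

### C. Proof of Theorem 2(3)

We use the following standard facts about separable metric spaces [20].

- Dimension is monotone under inclusion, and a countable union of closed sets of dimension at most $j$ has dimension at most $j$.
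- If $\dim K<k$, every continuous map from $K$ into a $k$-cube can be uniformly approximated by maps that omit a prescribed point.
- For a nonempty compact $K\subset\mathbb R^d$, the dimension is the largest $i$ such that the compactly supported Čech cohomology $H_c^i(U\cap K;\mathbb Z)$ is nonzero for some open $U$.

We also use the duality $H_c^{d-q}(U\cap K;\mathbb Z)\cong H_q(U,U\setminus K;\mathbb Z)$ for open $U\subset\mathbb R^d$ [21].

Write $\alpha=b\sqrt{2d}$ and $\epsilon=(C_1+2)d^{-1/4}$. Extend $F$ by $1$ to the left of $-1$ and by $0$ to the right of $1$. The extension is $1$-Lipschitz, so it suffices to prove
$$
\lfloor dF(b+\epsilon)\rfloor-1\ \le\ \dim\mathcal T_\alpha\ \le\ \lceil dF(b-\epsilon)\rceil.
$$

*Lower bound.* Let $k=\lfloor dF(b+\epsilon)\rfloor$. We may assume $k\ge1$, in which case $a(k/d)\ge b+\epsilon$. Theorem 1 gives a continuous map $f:[-1,1]^k\to\mathcal T_\alpha$ within $1/4$ of the coordinate inclusion. Let $K$ be its image.

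If $\dim K<k$, there is a continuous map $\pi:K\to\mathbb R^k\setminus\{0\}$ within $1/4$ of the coordinate projection. Then $\pi\circ f$ is within $1/2$ of the identity on $[-1,1]^k$ and omits zero. This contradicts Brouwer's theorem applied to $z\mapsto z-\pi(f(z))$. Hence $\dim\mathcal T_\alpha\ge k$.

*Upper bound.* Let $k=\lceil dF(b-\epsilon)\rceil$. We may assume $k<d$, in which case $a(k/d)\le b-\epsilon$. The set $\mathcal T_\alpha$ is contained in the union of the compact sets
$$
K_N=\{x:\ |x|\le N,\ h_r(x)\ge(\alpha-1)\log(1/r)\text{ for all }r\le1/N\}.
$$
Apply Theorem 1 to $-h$. Every continuous map from a finite complex of dimension at most $d-k$ can be uniformly approximated by maps into $\{\overline\tau\le\alpha-2\}$. This set is disjoint from $K_N$.

Let $U$ be open and $q\le d-k$. A class in $H_q(U,U\setminus K_N)$ is carried by a map of a finite complex of dimension at most $q$ into $U$, with a subcomplex mapped into $U\setminus K_N$. Approximate this map by one that misses $K_N$ entirely. If the approximation is close enough, the straight-line homotopy stays in $U$ and keeps the subcomplex in $U\setminus K_N$. The class is therefore zero.

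By duality, $H_c^i(U\cap K_N)=0$ for all $i\ge k$ and all open $U$. Thus $\dim K_N\le k-1$ for every $N$, and so $\dim\mathcal T_\alpha\le k-1$. ∎

## References

[1] A. Agaskar and Y. M. Lu, "Optimal detection of random walks on graphs: Performance analysis via statistical physics," arXiv:1504.06924, 2015.

[2] J.-P. Kahane, "Sur le chaos multiplicatif," *Ann. Sci. Math. Québec*, vol. 9, 1985.

[3] X. Hu, J. Miller, and Y. Peres, "Thick points of the Gaussian free field," *Ann. Probab.*, vol. 38, 2010.

[4] A. Cipriani and R. S. Hazra, "Thick points for Gaussian free fields with different cut-offs," *Ann. Inst. Henri Poincaré Probab. Stat.*, vol. 53, 2017.

[5] J. Aru, L. Papon, and E. Powell, "Thick points of the planar GFF are totally disconnected for all $\gamma\ne0$," *Electron. J. Probab.*, vol. 28, 2023.

[6] J. Ding, E. Gwynne, and Z. Zhuang, "Percolation of thick points of the log-correlated Gaussian field in high dimensions," arXiv preprint, 2024.

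[7] J. Ding, E. Gwynne, and Z. Zhuang, "Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension," arXiv:2310.03996, 2023.

[8] A. A. Contreras Hip and Z. Zhuang, "Weak exponential metrics for high-dimensional log-correlated Gaussian fields," arXiv:2512.06292, 2025.

[9] A. A. Contreras Hip and Z. Zhuang, "Bounds on the distance exponent for higher-dimensional Liouville first passage percolation," arXiv:2504.09141, 2025.

[10] B. Derrida, "Random-energy model: An exactly solvable model of disordered systems," *Phys. Rev. B*, vol. 24, 1981.

[11] E. Subag, "Following the ground states of full-RSB spherical spin glasses," *Comm. Pure Appl. Math.*, vol. 74, 2021.

[12] Y. V. Fyodorov and J.-P. Bouchaud, "Statistical mechanics of a single particle in a multiscale random potential: Parisi landscapes in finite-dimensional Euclidean spaces," *J. Phys. A*, vol. 41, 2008.

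[13] A. J. Bray and D. S. Dean, "Statistics of critical points of Gaussian fields on large-dimensional spaces," *Phys. Rev. Lett.*, vol. 98, 2007.

[14] O. Bobrowski and P. Skraba, "Homological percolation and the Euler characteristic," *Phys. Rev. E*, vol. 101, 2020.

[15] B. Duplantier, R. Rhodes, S. Sheffield, and V. Vargas, "Log-correlated Gaussian fields: An overview," in *Geometry, Analysis and Probability*. Birkhäuser, 2017.

[16] V. I. Bogachev, *Gaussian Measures*. American Mathematical Society, 1998.

[17] R. J. Adler and J. E. Taylor, *Random Fields and Geometry*. Springer, 2007.

[18] L. Erdős, H.-T. Yau, and J. Yin, "Rigidity of eigenvalues of generalized Wigner matrices," *Adv. Math.*, vol. 229, 2012.

[19] J. R. Munkres, *Elements of Algebraic Topology*. Addison-Wesley, 1984.

[20] W. Hurewicz and H. Wallman, *Dimension Theory*. Princeton University Press, 1941.

[21] E. H. Spanier, *Algebraic Topology*. McGraw-Hill, 1966.
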